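\documentclass[a4paper,11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corol}[theorem]{Corollary}
\newcommand{\OPTb}{\operatorname{OPT_{B\text{-}Tree}}}
\newcommand{\OPTbst}{\operatorname{OPT_{BST}}}
\newcommand{\IB}{\operatorname{IB}}
\newcommand{\Mix}{\operatorname{Mix}}
\newcommand{\bx}[1]{\langle #1\rangle}

\title{The Limits of Self-Adjusting B-trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Belga B-tree of Demaine, Iacono, Koumoutsos and Langerman is $O(\log\log N)$-competitive in the B-tree model when $B=\log^{O(1)}N$. Its authors asked whether the restriction on $B$ can be removed. They also conjectured that every binary search tree algorithm can be turned into a B-tree algorithm that is faster by a factor of $\log B$.

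We show that every deterministic online B-tree has competitive ratio $\Omega(\min\{\sqrt{\log B},\log_B N\})$. Hence deterministic B-trees cannot be dynamically optimal, and the restriction on $B$ cannot be removed. For $\log B\ge(\log N)^{2/3}$ the bound is tight: the optimal ratio is $\Theta(\log_B N)$, which can be as large as $(\log N)^{1/3}$. We also disprove the conjecture, even for randomized and offline transformations. On some sequences the best B-tree is faster than the best binary search tree by a factor of only $(\log\log B)^{O(1)}$.
\end{abstract}

\section{Introduction}\label{s:intro}

A search tree that rearranges itself can serve many sequences of searches much faster than its worst-case bound suggests. Competitive analysis~\cite{ST85a} measures how well it does so, by comparing its cost on every sequence with that of the best offline algorithm in the same model. An online algorithm with a constant ratio is \emph{dynamically optimal}~\cite{ST85b}. For binary search trees (BSTs) on $N$ keys, the best known ratio is the $O(\log\log N)$ of Tango trees~\cite{DHIP07}, whose analysis rests on Wilber's interleave bound~\cite{Wil89}. Recent preprints prove the same ratio for Greedy~\cite{Lew26}, and the ratio $O(\log\log N\cdot(\log\log\log N)^2)$ for splay trees~\cite{CHH26}. Whether a constant ratio is possible for BSTs is open.

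\paragraph{Self-adjusting B-trees.} In external memory~\cite{AV88}, data moves in blocks of size $B$, and the standard dictionary is the B-tree~\cite{BM72}. Bose, Dou\"ieb and Langerman~\cite{BDL08} gave a structure that is dynamically optimal among B-trees whose leaves all have the same depth. Demaine, Iacono, Koumoutsos and Langerman~\cite{DIKL21} dropped this balance condition and added rotations, obtaining a \emph{B-tree model} that coincides with the BST model for $B=2$. They proved that every search sequence $X$ satisfies
\begin{equation}\label{eq:transfer}
\OPTb(X)=\Omega\bigl(\OPTbst(X)/\log B\bigr).
\end{equation}
From this they derived their main theorem: the \emph{Belga B-tree} is $O(\log\log N)$-competitive if $B=\log^{O(1)}N$. For arbitrary $B$ their analysis gives the ratio $O(\log B+\log\log N)$, while a static B-tree has ratio $O(\log_B N)$. To our knowledge these are still the best upper bounds (see~\cite{IP26}), and no superconstant lower bound was known. A different notion of optimality in external memory, designed for updates and buffers, is studied in~\cite{BFK22}.

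\paragraph{Two open problems.} The first problem posed in~\cite{DIKL21} is to extend the ratio $O(\log\log N)$ to all $B$. The second is the conjecture that a BST algorithm of cost $k$ can always be converted into a possibly randomized B-tree algorithm of cost $O(1+k/\log B)$. They prove this for static trees. In general it would make~\eqref{eq:transfer} tight, up to a constant per search, and would solve the first problem. They single out splay trees and Greedy as special cases of interest.

\paragraph{Our Contribution.} After setting up the model and a charging scheme (\S\ref{s:model}), we answer the first problem negatively for deterministic algorithms (\S\ref{s:online}). Every deterministic online B-tree has competitive ratio
\[
\Omega\bigl(\min\{\sqrt{\log B},\ \log_B N\}\bigr),
\]
even with unlimited computation and memory. The optimal deterministic ratio is now bounded as follows.
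\begin{center}
\begin{tabular}{lll}
\hline
Block size & Lower bound (new) & Upper bound\\
\hline
$B=\log^{\Theta(1)}N$ & $\Omega(\sqrt{\log\log N})$ & $O(\log\log N)$\\
$\log\log N\le\log B\le(\log N)^{2/3}$ & $\Omega(\sqrt{\log B})$ & $O(\min\{\log B,\log_BN\})$\\
$(\log N)^{2/3}\le\log B\le\log N$ & $\Omega(\log_BN)$ & $O(\log_BN)$\\
\hline
\end{tabular}
\end{center}
In the last range, no deterministic online algorithm has an asymptotically better ratio than a B-tree that never changes.

We then disprove the conjecture (\S\ref{s:speedup}). There are sequences with
\[
\OPTb(X)=\Omega\bigl(\OPTbst(X)/(\log\log B)^6\bigr)
\]
on which the cost per search is far from constant. Since this bounds the offline optimum, randomization does not help. Together with~\cite{CHH26,Lew26}, it also refutes the special cases of splay trees and Greedy.

Both results are lower bounds: we do not reduce the upper bound of~\cite{DIKL21}. A gap remains in the first two rows of the table, and the optimal ratio of randomized online B-trees remains open (\S\ref{s:open}).

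\paragraph{Earlier ideas that we use.} Section~\ref{s:online} builds on the two arguments about static trees in~\cite[\S5]{DIKL21}: an adversary who walks to the boundaries of known blocks, and a layout with a random shift (see also~\cite{NGV96}). Comparing an algorithm with an average over levels recalls the lower bound for the parking permit problem~\cite{Mey05}. Our task is to defeat arbitrary self-adjusting B-trees, and to make a single search pay for many such walks. Section~\ref{s:speedup} starts from the bit-reversal sequence~\cite{Wil89}. Its recursive system of shortcuts comes from work on depth reduction in acyclic graphs~\cite{EGS75,Val77}. Composed and multiscale search sequences appear in~\cite{CCS20,LW20}. Dynamic optimality was previously refuted for tournament heaps~\cite{MPWZ19}.

\section{The B-tree model of computation}\label{s:model}

Logarithms are binary, and $[a]=\{0,\dots,a-1\}$. We write $L=\log B$ and assume $2\le B\le N$.

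\subsection{Operations and cost}

We use the model of~\cite{DIKL21}. A B-tree is a search tree on the keys $1,\dots,N$ whose nodes store between $1$ and $B-1$ keys. A node with $k$ keys has $k+1$ subtrees, possibly empty. A search places a pointer at the root and must bring it to the node that stores the requested key. Placing the pointer costs one unit, and so does each of the following operations.
\begin{description}
\item[Move:] The pointer goes to the parent or to a child.
\item[Rotate:] The keys of a node form a run in the sorted union of its own keys and those of its parent. A rotation moves each end of this run inward or outward, promoting or demoting keys, subject to the capacity of both nodes. Subtrees follow the key order.
\item[Split:] A key that is neither first nor last in its node moves up to the parent, which must not be full. The keys on its two sides form two sibling nodes. Splitting the root creates a new root.
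\item[Join:] This reverses a split. A parent that becomes empty is replaced by the joined node.
\end{description}
The optimal offline costs of a sequence $X$ of $m$ searches are $\OPTb(X)$ and, for $B=2$, $\OPTbst(X)$. Both are at least $m$. An online algorithm is $c$-competitive if its cost is at most $c\cdot\OPTb(X)$ plus a term that depends only on $N$ and $B$. As in~\cite{DIKL21}, the cost of building an initial tree belongs to this term, so each algorithm may choose its own. Our lower bounds hold for every initial tree and for arbitrarily long sequences.

\subsection{Ranges and events}

The \emph{range} of a node is the set of keys in its subtree. It is an interval, and different nodes have different ranges. Every operation acts on one node, whose range it preserves, and on at most two children of that node. We say that it \emph{touches} the ranges that these nodes have just before or just after it. Placing the pointer touches the range of the root.

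An \emph{event} is a pair consisting of an operation and an interval that it touches. An operation causes at most four events. An interval can become a range, or cease to be one, only when it is touched.

\begin{lemma}\label{lem:touch}
Suppose that a window of time contains a moment at which the interval $R$ is a range, and also contains a complete search for a key of $R$. Then $R$ is touched during the window.
\end{lemma}
\begin{proof}
Otherwise $R$ is a range throughout the window, and no operation acts on its node. The search then starts outside the subtree of this node and can never enter it.
\end{proof}

\begin{lemma}\label{lem:capacity}
Fix a B-tree and a family of disjoint nonempty intervals of keys. Assign each interval to the smallest range that contains it. Then at most $B-1$ intervals are assigned to any one range.
\end{lemma}
\begin{proof}
If $I$ is assigned to the range of $u$, then $u$ stores a key of $I$. Otherwise $I$ would lie within the range of a single child of $u$.
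\end{proof}

\subsection{Stacked sequences}

Every search costs at least one unit, which could hide the differences that we want to exhibit. We therefore let each search take one step in each of $M$ nested subproblems.

Fix integers $n\ge2$ and $M\ge1$ with $2n^M\le N$. Identify a string $x\in[n]^M$ with the odd key $2v+1$, where $v$ is the value of $x$ in base $n$, first digit most significant. For a string $\pi$ of length at most $M$, let $I_\pi$ be the smallest interval that contains all strings with prefix $\pi$. If $|\pi|<M$, we call $I_\pi$ a \emph{region}, and $I_{\pi0},\dots,I_{\pi(n-1)}$ its \emph{slots}. A slot is either a region or a single key, and consecutive slots are separated by one even key. There are at most $2n^{M-1}$ regions.

A search for $x$ \emph{visits} $M$ nested regions and \emph{selects} one slot in each. We describe a search sequence by giving, for every region, the list of slots selected on its successive visits. A sequence of $m$ searches makes $mM$ visits.

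An interval $R$ is \emph{inner} for a region $\rho$ if $R\subsetneq\rho$ and $R$ contains a slot of $\rho$. It \emph{ends in} $\rho$ if its smallest or largest key lies in $\rho$. During an execution, $\rho$ \emph{earns} $1$ for every event on an interval that is inner for $\rho$. It also earns $1/(2M)$ for every event on an interval that ends in $\rho$.

\begin{lemma}\label{lem:earn}
The total earnings of all regions are at most $8$ times the cost of the execution.
\end{lemma}
\begin{proof}
Two regions that contain $R$ are nested, and the smaller lies within a slot of the larger. So $R$ is inner for at most one region. Every key lies in at most $M$ regions, so $R$ ends in at most $2M$. Each event therefore pays at most $2$, and each operation causes at most four events.
\end{proof}

\section{A lower bound for online B-trees}\label{s:online}

\paragraph{High-level overview.} We arrange the slots of each region as the vertices of a binary tree, and select them along a walk in that tree. An offline algorithm cuts the tree every $M$ levels, so that the walk crosses a cut once in $M$ steps on average. It keeps the current pieces of all $M$ nested regions in a single node. This takes about $2^{M^2}$ keys, which is where $\sqrt{\log B}$ comes from. A deterministic online algorithm must also cut the tree somewhere. The adversary knows where, and leads the walk across a cut every $O(1)$ steps in every region.

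\paragraph{Local sequences.} Set
\[
D=\lceil 2L\rceil,\qquad n=2^D-1,\qquad M=\left\lfloor\min\left\{\frac{\sqrt L}{2},\ \frac{\log N}{4L}\right\}\right\rfloor .
\]
We assume that $M\ge1$ and that $B$ exceeds a suitable absolute constant; otherwise the claimed lower bound is only a constant. Then $2n^M\le N$, and
\begin{equation}\label{eq:params}
(3/2)^{D-1}\ge 4MDB,\qquad\qquad 6\,(D\,2^M)^M<B .
\end{equation}
The first inequality holds because $(3/2)^2>2$. The second holds because $M^2\le L/4$ and $M\log D=o(L)$.

Let $G$ be the perfect binary tree with $D$ levels. In each region, identify the slots with the vertices of $G$ in symmetric order. A vertex counts as its own ancestor. A search sequence is \emph{local} if, in every region, the first slot selected is the root of $G$ and each later one is equal or adjacent to the previous one.

\begin{lemma}\label{lem:offline}
Every local sequence $X$ of $m$ searches has $\OPTb(X)=O(m)$.
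\end{lemma}

We postpone the proof to the end of the section, and turn to the adversary.

\paragraph{Finding an expensive walk.} The next lemma assumes nothing about the shape of the B-tree. In particular, its ranges need not be aligned with regions or with subtrees of $G$.

\begin{lemma}\label{lem:attack}
For every B-tree and every region $\rho$, there are a connected set $S$ of vertices of $G$ that includes the root, and a set $\mathcal R$ of ranges that each contain a slot in $S$, such that one of the following holds:
\begin{enumerate}[(i)]
\item $|\mathcal R|\ge|S|/4$, and all members of $\mathcal R$ are inner for $\rho$;
\item $|\mathcal R|\ge2M|S|$, and all members of $\mathcal R$ end in $\rho$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $W=2MD$. Suppose that at least $W$ ranges contain the first slot of $\rho$ and end in $\rho$. Then (ii) holds, with $S$ the path from the root of $G$ to its leftmost leaf. The last slot is symmetric. So assume that there are fewer than $W$ such ranges for each of these two slots.

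Call a slot \emph{covered} if it is contained in a range that is inner for $\rho$. Let $R$ be the smallest range containing some uncovered slot. If $R\supseteq\rho$, then $R$ is the smallest range containing $\rho$. Otherwise, since $R$ is not inner, it extends beyond $\rho$ on exactly one side. It then contains the first or the last slot, and it ends in $\rho$. Thus there are fewer than $2W$ possibilities for $R$. By Lemma~\ref{lem:capacity}, fewer than $2WB=4MDB$ slots are uncovered.

If the root of $G$ is covered, then (i) holds with $S$ consisting of the root alone. Otherwise let $U$ be the set of vertices all of whose ancestors are uncovered. Let $s_d$ be the number of vertices of $U$ of depth at most $d$, so that $s_0=1$. By~\eqref{eq:params}, some $d\in\{1,\dots,D-1\}$ satisfies $s_d\le\frac32s_{d-1}$.

Let $S$ consist of the vertices of $U$ of depth at most $d-1$, together with all their children. Then $|S|=2s_{d-1}+1$, and
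\[
|S\setminus U|=2s_{d-1}+1-s_d\ \ge\ s_{d-1}/2+1\ \ge\ |S|/4 .
\]
Each vertex of $S\setminus U$ is covered, and all its proper ancestors are uncovered. The lowest common ancestor of two such vertices is therefore an uncovered slot that lies between them in key order. So no inner range contains both. Choosing one inner range for each vertex of $S\setminus U$ gives (i).
\end{proof}

\begin{theorem}\label{thm:online}
Every deterministic online algorithm in the B-tree model has competitive ratio $\Omega(\min\{\sqrt{\log B},\log_BN\})$.
\end{theorem}
\begin{proof}
The adversary gives each region its selections in \emph{batches}. It builds the next key digit by digit. When it reaches a region with no selections left, it applies Lemma~\ref{lem:attack} to that region and to the current tree of the algorithm. The new batch is a depth-first tour of $S$ from the root back to the root, and consists of $2|S|-1$ selections. The resulting sequence $X$ is local.

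Consider a completed batch of a region $\rho$. Its window runs from the start of the search that makes its first selection to the end of the search that makes its last. Each member of $\mathcal R$ is a range at the start of the window, and contains a key that is searched for during it. By Lemma~\ref{lem:touch}, all of them are touched in the window. So $\rho$ earns at least $|S|/4$ in the window, which is at least $1/8$ per selection. The windows of different batches of $\rho$ are disjoint.

Each region has at most one unfinished batch, with fewer than $2n$ selections. Unfinished batches thus account for at most $4n^M\le2N$ of the $mM$ visits. By Lemma~\ref{lem:earn}, the algorithm pays at least $(mM-2N)/64$. By Lemma~\ref{lem:offline}, $\OPTb(X)=O(m)$. Letting $m$ grow shows that the ratio is $\Omega(M)$.
\end{proof}

\begin{corol}\label{cor:online}
The optimal competitive ratio of deterministic online B-trees is:
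\begin{enumerate}[(i)]
\item unbounded, whenever $B\to\infty$ and $\log_BN\to\infty$;
\item $\omega(\log\log N)$, whenever $\log B=\omega((\log\log N)^2)$ and $\log B=o(\log N/\log\log N)$;
\item $\Theta(\log_BN)$, whenever $\log B\ge(\log N)^{2/3}$.
\end{enumerate}
\end{corol}
\begin{proof}
Parts (i) and (ii) are immediate. In (iii) we have $\sqrt{\log B}\ge\log_BN$. A static balanced B-tree matches the lower bound, because $\OPTb(X)\ge m$.
\end{proof}

\paragraph{Serving local sequences offline.} It remains to prove Lemma~\ref{lem:offline}. Fix a shift $\theta\in[M]$. A vertex of $G$ other than the root is a \emph{gate} if its depth is congruent to $\theta$ modulo $M$. The \emph{finger} of a region is the vertex selected there most recently, initially the root. For a region $\rho$ and a gate $c$, let $I(\rho,c)$ be the smallest interval containing the slots of $\rho$ in the subtree of $c$.

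\smallskip\noindent\emph{The tree.} The root of our B-tree stores only the key $2n^M$. Larger keys are never requested, and stay in its right subtree. Its left child, the \emph{top node}, has range $\{1,\dots,2n^M-1\}$. The ranges below the top node are exactly the intervals $I(\rho,c)$ for which the gate $c$ is not an ancestor of the finger of $\rho$. A node stores the keys of its range that lie in no smaller range.

These intervals are nested or disjoint, and all have odd endpoints. Hence every node is nonempty, and consecutive children of a node are separated by a key of that node. So they define a search tree.

\smallskip\noindent\emph{Node sizes.} Call a vertex \emph{active} in $\rho$ if every gate among its ancestors is an ancestor of the finger of $\rho$. An active vertex lies fewer than $M$ levels below some ancestor of the finger. So a region has at most $A=D2^M$ active vertices.

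The top node stores an odd key exactly when each of its digits is active in the corresponding region. There are at most $A^M$ such keys. Each child of the top node has a range $I(\rho,c)$, where $\rho$ is reached through active digits and the parent of $c$ is active. There are at most $2A^{M-1}\cdot2A=4A^M$ such children. The even keys of a node separate consecutive items in the merged list of its odd keys and its children. So the top node stores at most $6A^M$ keys, and $6A^M<B$ by~\eqref{eq:params}.

The same count applies to a node with range $I(\rho,c)$. There, the vertices fewer than $M$ levels below $c$ take the place of the active vertices of $\rho$.

\smallskip\noindent\emph{Searching.} To search for $x$, we update the fingers of its $M$ regions from the outermost inward. If the finger of $\rho$ steps down into a gate $c$, then $I(\rho,c)$ must cease to be a range. If it steps up out of $c$, then $I(\rho,c)$ must become a range. Otherwise nothing changes. The earlier digits of $x$ are already fingers, and the parent of $c$ is active. So $I(\rho,c)$ is, or must become, the range of a child of the top node. After all $M$ updates, the top node stores $x$.

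Creating such a child takes $O(1)$ operations. The child must receive a proper run of the keys of the top node, which at this point has at least three keys. By symmetry, suppose that the run omits the first key. Split the top node at its second key, which moves to the root. Rotate this key down into the left part, which makes the right part a child of the left part. One more rotation demotes every key but the first into this child, and another promotes those outside the desired run. Reversing these steps removes a child. No capacity is exceeded along the way.

\smallskip\noindent\emph{Cost.} Each of the $mM$ visits moves a finger along at most one edge of $G$. The lower end of an edge is a gate for exactly one value of $\theta$. For some $\theta$, therefore, at most $m$ visits create or remove a range, and the total cost is $O(m)$. This proves Lemma~\ref{lem:offline}.\qed

\medskip
With $\theta$ chosen at random, this algorithm is online. Local sequences therefore give no lower bound for randomized algorithms against an oblivious adversary.

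\section{BSTs cannot always be sped up by a factor of \texorpdfstring{$\log B$}{log B}}\label{s:speedup}

We now construct a sequence that is easy for BSTs and almost equally hard for every B-tree, online or offline.

\paragraph{High-level overview.} The slots of a region are now the leaves of a $K$-ary tree. We go through them in digit-reversed order, and around each leaf we select variants that differ from it in at most two digits. These selections change few preferred children, so a BST serves them quickly. If a B-tree pays little in the region, most of the variants must be reachable without entering a new node. We show that such variants can be chained, and that the chains reach more slots than the available nodes can hold.

\paragraph{The sequence.} Let $B$ exceed a suitable absolute constant. Set
\[
r=\lceil\log L\rceil+4,\qquad D=2^{r+1},\qquad n=K^D,\qquad M=\lceil L\rceil,
\]
where $K$ is the power of two with $32r\le K<64r$. Then $\log(2n^M)=O(L^2\log r)$, so $2n^M\le N$ whenever $N\ge2^{L^3}$.

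In each region, identify the slots with the strings in $[K]^D$ in lexicographic order. Positions in a string are numbered $0,\dots,D-1$. We write $t[\ell\gets c]$ for the string $t$ with its digit at position $\ell$ replaced by $c$. For a string $y$ of length at most $D$, the \emph{box} $\bx y$ is the smallest interval containing all slots with prefix $y$. The digits $0$ and $K-1$ are \emph{extreme}.

Each region repeats the following \emph{period} forever. A period has one \emph{round} for each $t\in[K]^D$, in increasing order of $\sum_it_iK^i$. Thus position $0$ changes fastest. Round $t$ selects, in any fixed order, the slots
\[
t[\ell\gets c][\ell'\gets c']
\]
for all positions $\ell<\ell'$ such that $\ell'-\ell\in\{1,2,4,\dots\}$, all digits $c$, and both extreme digits $c'$. A round has at least $D$ and at most $2KD(r+1)$ selections.

Let $X$ consist of the first $m$ searches of the resulting sequence. We take $m$ large enough that unfinished periods account for at most half of the $mM$ visits, and that $m\ge DN$.

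\paragraph{The cost in the BST model.} Take a perfect BST on $N'$ keys as a reference tree. Let $\IB(X)$ count the times that a search passes through one of its nodes in the opposite direction from the previous search through that node. Tango trees execute $X$ at cost $O((\IB(X)+m+N')\log\log N')$~\cite{DHIP07}.

\begin{lemma}\label{lem:bst}
$\OPTbst(X)=O(mM\,r\log r)$.
\end{lemma}
\begin{proof}
Put the key $2n^M$ at the root, and keep a Tango tree on the $N'=2n^M-1$ smaller keys as its left subtree. Then $\log\log N'=O(r)$. Since $K$ is a power of two, each box is a subtree of the reference tree, and each digit corresponds to $\log K$ of its levels.

A \emph{switch} at a box $\bx y$ with $|y|=d<D$ is a pair of consecutive visits to that box whose slots differ at position $d$. Then $\IB(X)$ is at most $\log K$ times the number of switches. There are two kinds of switch.

In the first kind, one of the two slots differs from its own round at position $d$. A selection differs from its round in at most two positions, so there are at most $4mM$ such switches.

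In the second kind, the two rounds differ at position $d$. This digit of the round changes $K^{D-d}$ times per period, and there are $K^d$ boxes with $|y|=d$. So each period, finished or not, contributes at most $DK^D$ such switches. A finished period has at least that many visits. The unfinished ones contribute $O(DN)$ in total.

Hence $\IB(X)=O(mM\log K)$, and the lemma follows.
\end{proof}

\paragraph{Heavy rounds and bad cells.} Fix any B-tree execution of $X$, a region $\rho$, and a finished period of $\rho$. The \emph{span} of a round begins with the search that makes its first selection. It lasts until the span of the next round of $\rho$ begins, or until the execution ends.

Let $W=2MD$. A round is \emph{heavy} if its span contains at least $W$ events on intervals that end in $\rho$. Otherwise it is \emph{light}. During a heavy round, $\rho$ earns at least $D$.

A \emph{cell} is a pair $(\tau,\ell)\in[K]^D\times[D]$. Consider an event in the span of round $t$ on an interval $R$ that is inner for $\rho$. Let $y$ be the longest string with $R\subseteq\bx y$. The event \emph{spoils} the cell $(\tau,\ell)$ if
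\begin{enumerate}[(a)]
\item $t_\ell\ne\tau_\ell$, and $t_i=\tau_i$ for all $i>\ell$; and
\item $y$ is a prefix of $\tau$, and $|y|\ge\ell$.
\end{enumerate}
A cell is \emph{bad} if some event of the period spoils it.

An event spoils at most $K+1$ cells. Indeed, if $\ell=|y|$, then $y$ and $t$ determine every digit of $\tau$ except $\tau_\ell$, which leaves at most $K$ cells. If $\ell<|y|$, then $\ell$ must be the last position below $|y|$ at which $y$ and $t$ differ, and $\tau$ is then determined.

\paragraph{Routes.} Fix a \emph{shift} $s\in[2^r]$ and put $E=s+2^r$, so that $E\le D-1$. A \emph{route} from $t$ consists of positions $\ell_1<\dots<\ell_q<\ell_{q+1}=E$ and strings $t=\tau^0,\tau^1,\dots,\tau^q$, with $q\ge0$, such that for $1\le i\le q$:
\begin{itemize}
\item $\ell_i>s$, and $\ell_{i+1}-\ell_i$ is a power of two;
\item $\tau^i$ differs from $\tau^{i-1}$ exactly at position $\ell_i$, and its digit there is not extreme;
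\item the cell $(\tau^i,\ell_i)$ is not bad.
\end{itemize}
Its \emph{destination} is $\tau^q$. The next two lemmas bound the number of destinations from both sides.

\begin{lemma}\label{lem:few}
For every shift, the routes from a light round $t$ have at most $WB$ destinations.
\end{lemma}
\begin{proof}
Consider the B-tree at the start of the span of $t$, and a route with $q\ge1$. For $1\le i\le q+1$, let $z_i$ be the prefix of $\tau^q$ of length $\ell_i$. Then $z_i$ is also a prefix of $\tau^{i-1}$. Let $R$ be the smallest range containing $\bx{z_{q+1}}$.

For $i\le q$, the digit that follows $z_i$ in $\tau^q$ is not extreme. Since $R$ is an interval, this gives
\begin{equation}\label{eq:extreme}
R\not\subseteq\bx{z_i}\quad\Longrightarrow\quad R\supseteq\bx{z_ic'}\text{ for some extreme digit }c'.
\end{equation}

We claim that $R\not\subseteq\bx{z_1}$. Suppose otherwise. Then $R$ is inner for $\rho$, since $\ell_1\ge1$. Let $i\le q$ be largest with $R\subseteq\bx{z_i}$. Then $R$ contains $\bx{z_{i+1}c'}$ for some extreme $c'$. This follows from~\eqref{eq:extreme} if $i<q$, and from the definition of $R$ if $i=q$. Moreover, the longest $y$ with $R\subseteq\bx y$ extends $z_i$ and is a prefix of $z_{i+1}$. So (b) holds for the cell $(\tau^i,\ell_i)$.

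Let $t'=\tau^i[\ell_i\gets t_{\ell_i}]$. Since $\ell_{i+1}-\ell_i$ is a power of two, round $t'$ selects the slot $\tau^i[\ell_{i+1}\gets c']$. This slot lies in $\bx{z_{i+1}c'}$, and hence in $R$. By Lemma~\ref{lem:touch}, $R$ is touched in the span of some round $t''$ between $t$ and $t'$ inclusive.

The strings $t$ and $t'$ agree at all positions from $\ell_i$ onward. By the order of the rounds, $t''$ agrees with them there as well. So $t''$ differs from $\tau^i$ at position $\ell_i$ and agrees with it at all later positions, which is (a). The cell $(\tau^i,\ell_i)$ is therefore bad. This contradiction proves the claim.

By~\eqref{eq:extreme}, $R$ contains $\bx{z_1c'}$ for some extreme $c'$. As $z_1$ is a prefix of $t$, round $t$ selects a slot in this box. By Lemma~\ref{lem:touch}, $R$ is touched in the span of $t$. Now either $R$ is the smallest range containing $\rho$, or $R$ ends in $\rho$. Since $t$ is light, there are at most $W$ possibilities for $R$.

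All destinations agree with $t$ from position $E$ onward, so different destinations give disjoint boxes $\bx{z_{q+1}}$. By Lemma~\ref{lem:capacity}, there are at most $W(B-1)$ destinations other than $t$ itself.
\end{proof}

\begin{lemma}\label{lem:many}
Suppose that at most a $1/8$ fraction of the rounds are heavy, and at most a $1/(16r)$ fraction of the cells are bad. Then, for some shift and some light round $t$, the routes from $t$ have at least $B^4$ destinations.
\end{lemma}

We prove this at the end of the section. First we derive the result.

\begin{theorem}\label{thm:speedup}
Let $B$ be sufficiently large, and let $N\ge2^{\log^3B}$. For all sufficiently large $m$ there is a sequence $X$ of $m$ searches with
\[
\OPTb(X)=\Omega\!\left(\frac{m\log B}{(\log\log B)^4}\right)
\quad\text{and}\quad
\OPTbst(X)=O\bigl(m\log B\,(\log\log B)^2\bigr).
\]
\end{theorem}
\begin{proof}
The second bound follows from Lemma~\ref{lem:bst}. For the first, note that $WB=O(L^2B)<B^4$. By Lemmas~\ref{lem:few} and~\ref{lem:many}, every finished period of a region has more than $K^D/8$ heavy rounds or more than $DK^D/(16r)$ bad cells. In either case the region earns at least
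\[
\frac{DK^D}{16r(K+1)}
\]
during the period. The period has at most $2KD(r+1)K^D$ visits, and $K=\Theta(r)$. So the region earns $\Omega(1/r^4)$ per visit. Finished periods contain at least $mM/2$ visits. By Lemma~\ref{lem:earn}, the execution costs $\Omega(mM/r^4)$.
\end{proof}

\begin{corol}\label{cor:speedup}
There is no transformation, even randomized or offline, that turns every BST execution of $m$ searches with total cost $k$ into a B-tree execution of expected cost $O(m+k/\log B)$. No such transformation exists even if it is applied only to splay trees, or only to Greedy.
\end{corol}
\begin{proof}
Take $X$ from Theorem~\ref{thm:speedup}, with $N=2^{\lceil\log^3B\rceil}$. For an optimal BST execution, the transformed cost would be $O(m(\log\log B)^2)$. For large $B$ this is less than $\OPTb(X)$.

Splay trees~\cite{CHH26} and Greedy~\cite{Lew26} both have cost $O(\OPTbst(X)\log\log N(\log\log\log N)^2)$, plus a term that depends only on $N$. Here $\log\log N=O(\log\log B)$. For large $m$ the transformed cost would be $O(m(\log\log B)^4)$, which is again less than $\OPTb(X)$.
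\end{proof}

Theorem~\ref{thm:speedup} also limits the method of~\cite{DIKL21}, for randomized algorithms as well. The best lower bound that~\eqref{eq:transfer} and the trivial bound provide is $\max\{m,\OPTbst(X)/\log B\}$. On our sequence, every algorithm exceeds it by a factor of $\Omega(\log B/(\log\log B)^6)$. For $B=\log^{\Theta(1)}N$, the ratio of Belga B-trees is thus the best that this method can prove, up to a factor of $O((\log\log\log N)^6)$.

\paragraph{Constructing many routes.} It remains to prove Lemma~\ref{lem:many}. We choose a route at random, by a procedure that preserves the uniform distribution, and show that its destination has large entropy.

\smallskip\noindent\emph{The procedure.} For $A\subseteq[K]^D$, a position $a$, and $j\ge0$ with $a+2^j\le D-1$, we define a random map $\Mix(A,a,j)$ from $A$ to $A$. For $j=0$ it is the identity. For $j\ge1$, let $\ell=a+2^{j-1}$ and
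\[
A'=\{\tau\in A:\ \tau_\ell\text{ is not extreme and }(\tau,\ell)\text{ is not bad}\}.
\]
A \emph{line} is a set of $K$ strings that differ only at position $\ell$. Let $A''$ consist of the strings of $A'$ whose line contains at least three strings of $A'$. The map fixes every string of $A\setminus A''$. On a string of $A''$ it performs three steps, with independent randomness:
\begin{enumerate}
\item apply $\Mix(A'',a,j-1)$;
\item replace the current string by a uniformly random other string of $A''$ on its line;
\item apply $\Mix(A'',\ell,j-1)$.
\end{enumerate}

Step 2 preserves the uniform distribution on $A''$. By induction, $\Mix(A,a,j)$ preserves the uniform distribution on $A$. Also by induction, it changes only positions strictly between $a$ and $a+2^j$, in increasing order. If we list $a$, the changed positions, and $a+2^j$, then consecutive entries differ by a power of two. Every change produces a digit that is not extreme and a cell that is not bad. Hence every output of $\Mix(A,s,r)$ on input $t$ is the destination of a route from $t$.

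\smallskip\noindent\emph{Entropy.} Let $H(A,a,j)$ be the sum, over all inputs in $A$, of the entropy of the output. The three steps change disjoint sets of positions, so the input and the output determine both intermediate strings. If the input is uniform on $A''$, then so are the intermediate strings. Step 2 has at least two equally likely outcomes. The chain rule therefore gives
\[
H(A,a,j)\ \ge\ H(A'',a,j-1)+|A''|+H(A'',\ell,j-1).
\]
It follows that $H(A,s,r)$ is at least the sum of $|A''|$ over the $2^{r-1}$ calls with $j=1$ in its recursion tree.

\smallskip\noindent\emph{The sets stay large.} Write $\delta(A)=1-|A|/K^D$, and let $\beta_\ell$ be the fraction of strings $\tau$ for which $(\tau,\ell)$ is bad. Then $\delta(A')\le\delta(A)+\beta_\ell+2/K$. A line that loses strings in passing from $A'$ to $A''$ loses at most two, and has at least $K-2$ strings outside $A'$. Thus
\[
\delta(A'')\le\Bigl(1+\frac2{K-2}\Bigr)\Bigl(\delta(A)+\beta_\ell+\frac2K\Bigr).
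\]

Start the recursion with $A$ equal to the set of light rounds, so that $\delta(A)\le1/8$. Choose the shift $s$ uniformly from $[2^r]$. Fix a call with $j=1$. It is the last in a chain of $r$ nested calls, each of whose positions $\ell$ equals $s$ plus a fixed offset. For each of these positions,
\[
\mathbb E_s[\beta_\ell]\ \le\ 2^{-r}\sum_{i\in[D]}\beta_i\ \le\ \frac{D}{2^r\cdot16r}\ =\ \frac1{8r}.
\]
Since $K\ge32r$, we have $2r/K\le1/16$ and $(1+2/(K-2))^r\le e^{1/15}<8/7$. The set $A''$ of the fixed call therefore satisfies
\[
\mathbb E_s[\delta(A'')]\ \le\ \frac87\Bigl(\frac18+\frac18+\frac1{16}\Bigr)\ <\ \frac12 .
\]

Summing over the $2^{r-1}$ calls gives $\mathbb E_s[H(A,s,r)]\ge2^{r-2}K^D$. Since $|A|\le K^D$, there are a shift $s$ and a light round $t$ for which the output has entropy at least $2^{r-2}\ge4L$. This output takes at least $2^{4L}=B^4$ different values, which proves Lemma~\ref{lem:many}.\qed

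\section{Open Problems}\label{s:open}

The main remaining question is the optimal deterministic ratio for $\log\log N\le\log B\le(\log N)^{2/3}$. It is $\Omega(\sqrt{\log B})$ and $O(\log B)$. An upper bound of $O(\sqrt{\log B})$ would give ratio $O(\sqrt{\log\log N})$ for $B=\log^{\Theta(1)}N$. By Theorem~\ref{thm:speedup}, proving it would require lower bounds on $\OPTb$ that do not come from BSTs through~\eqref{eq:transfer}.

Second, can a randomized B-tree be $O(\log\log N)$-competitive for every $B$? Theorem~\ref{thm:online} does not exclude this, but the same obstacle applies.

Finally, Theorem~\ref{thm:speedup} leaves room for a speedup of $(\log\log B)^{O(1)}$. Does every BST execution admit a speedup that tends to infinity with $B$, apart from a constant cost per search? Or are there expensive sequences on which B-trees gain only a constant factor?

\end{document}
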